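\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[WEBS AND MONOMIAL MODELS]
{WEBS AND MONOMIAL MODELS \\ FOR SINGULAR LEVI-FLAT HYPERSURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Levi foliation of a real analytic Levi-flat hypersurface extends, around every singular point, to a holomorphic web with a meromorphic first integral. We deduce a resolution theorem with monomial local models, in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold of dimension $n\ge2$, and let $M\subset X$ be a {\bf real analytic hypersurface}, that is, a closed real analytic subset of dimension $2n-1$. We write $M_{reg}$ for the set of points near which $M$ is a real analytic submanifold of that dimension. The hypersurface is {\bf Levi-flat} if $M_{reg}$ is foliated by complex hypersurfaces. By a theorem of E. Cartan, $M$ is then given near each point of $M_{reg}$ by $\im F=0$, where $F$ is a holomorphic submersion. We call $F$ a {\bf Cartan coordinate}. Its levels extend the {\bf Levi foliation} to a holomorphic foliation, whose germ does not depend on $F$. At singular points such an extension may not exist.

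\begin{example}\label{ex1}{\rm
The parabolas $z_2=(z_1+t)^2$, $t\in\R$, fill the closure of the regular part of a Levi-flat hypersurface in $\C^2$ \cite{Br1}. Letting $t$ be complex, we get two parabolas through a generic point. The Levi foliation thus extends to a two-valued foliation, which becomes single-valued on the surface with coordinates $(z_1,t)$.}
\end{example}

Brunella \cite{Br1} proved that a change of ambient space always suffices. Let us call {\bf model} of $M$ the data of a complex manifold $Y$ of dimension $n$, a Levi-flat real analytic hypersurface $N\subset Y$, a singular holomorphic foliation $\F$ on $Y$ extending the Levi foliation of $N$, a holomorphic map $\pi:Y\to X$ and an open subset $N_0\subset N$, such that
\begin{enumerate}
\item[(i)] $\pi:N_0\to M_{reg}$ is an isomorphism;
\item[(ii)] $\pi:\overline{N_0}\to\overline{M_{reg}}$ is proper.
\end{enumerate}
His theorem says that models exist. It leaves the singularities of $N$ and $\F$ uncontrolled. For $n\le3$ he proposes to simplify them by the reduction theorems of Seidenberg and Cano \cite{Can}. We obtain a resolution in every dimension. Below, $y^\alpha=y_1^{\alpha_1}\cdots y_n^{\alpha_n}$ is a nonconstant monomial, called {\bf primitive} if $\gcd(\alpha_1,\dots,\alpha_n)=1$.

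\begin{theorem}\label{thm1}
Let $M\subset X$ be a Levi-flat real analytic hypersurface.
\begin{enumerate}
\item[(a)] $M$ has a model with $N=\overline{N_0}$ such that, in suitable coordinates centred at any point of $N$, the foliation $\F$ has a primitive monomial first integral $y^\alpha$, and $N=\{y^\alpha\in\gamma\}$ for a germ of real analytic curve $\gamma\subset(\C,0)$.
\item[(b)] If $\overline{M_{reg}}$ is compact, or if $X$ is replaced by a relatively compact open subset, then $M$ also has a model such that, in suitable coordinates centred at any point of $N$, the foliation $\F$ has a monomial first integral $y^\alpha$ and
$$N=\{\im y^\alpha=0\}.$$
\end{enumerate}
\end{theorem}

In general $N$ cannot be made smooth (Example \ref{ex2}).

The theorem rests on a local result. A {\bf web} on a polydisc $U$ is a closed analytic subset $W$ of $PT^*U=U\times\C P^{n-1}$, of pure dimension $n$, whose components project onto $U$, and on which the contact distribution is integrable. Near a generic point of $U$ it consists of the graphs of finitely many foliations. Their number is the {\bf degree} of $W$. A {\bf meromorphic first integral} of $W$ is a nonconstant meromorphic function on $W$ which is constant along the leaves of these foliations.

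\begin{theorem}\label{thm2}
Let $M$ be an irreducible germ at $0\in\C^n$ of Levi-flat real analytic hypersurface. On a small polydisc $U$ centred at $0$ there exist:
\begin{enumerate}
\item[(a)] an irreducible web $W$ which contains the complex tangent hyperplanes of $M_{reg}\cap U$ and has a meromorphic first integral;
\item[(b)] a form $P(z,t)=\sum_{j=0}^da_j(z)t_0^{d-j}t_1^j$, with $a_j\in\mathcal O(U)$ and $P(\cdot,t)\not\equiv0$ for all $t\in\C P^1$, such that each Levi leaf of $M_{reg}\cap U$ lies in $\{P(\cdot,t)=0\}$ for some $t\in\R P^1$.
\end{enumerate}
\end{theorem}

The existence of $W$ answers the question, left open in \cite[\S2]{Br1}, of whether the differential equation of the leaves is always algebraic in the derivatives. Shafikov and Sukhov \cite{S-S} obtained a web with a first integral when $M$ is algebraic, and when $0$ is not {\bf dicritical}, i.e. not in the closure of infinitely many leaves. Theorem \ref{thm2} removes these hypotheses.

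Any irreducible web tangent to $M$ shares a real hypersurface with $W$, and so equals $W$. Hence (a) also solves, for irreducible webs, the problem of Cerveau and Lins Neto \cite{C-L} on the existence of first integrals of webs tangent to Levi-flat hypersurfaces. They settled the case of degree one, of which another proof is in \cite{Br2}. Partial results in higher degree are in \cite{Fer} and \cite{S-F}.

Part (b) shows that all Levi-flat germs come from one sequence of algebraic ones. Let $R_d\subset\C^{d+1}$ be the real algebraic cone of those binary forms of degree $d$ which have a root in common with their conjugate. It is defined by a resultant.

\begin{corollary}\label{cor1}
An irreducible germ of real analytic hypersurface is Levi-flat if and only if it is an irreducible component of $a^{-1}(R_d)$, for some $d$ and some holomorphic germ $a:(\C^n,0)\to\C^{d+1}$ whose image is not contained in $R_d$.
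\end{corollary}

Brunella also asked for a subanalytic version of his theorem. The literal one is false (Example \ref{ex3}). We have a positive result for a class of sets modelled on the subanalytic hypersurfaces of \cite{S-S}. Say that a closed set $M\subset X$ is {\bf parametrised} if every point has a connected neighbourhood $U$ with
\begin{equation}\label{eq1}
M\cap U=\bigcup_{t\in[0,1]}\{P(\cdot,t)=0\},
\end{equation}
where $P$ is holomorphic on $U\times\Omega$, for a domain $\Omega\supset[0,1]$ in $\C$, and $P(\cdot,t)\not\equiv0$ for $t\in[0,1]$. Such a set is subanalytic, of dimension at most $2n-1$, and $M_{reg}$ is Levi-flat. Its Levi foliation need not extend to a web (Example \ref{ex4}).

\begin{theorem}\label{thm3}
Theorem \ref{thm1}(a) holds for parametrised sets, except that $N$ is only subanalytic and $\gamma$ is a finite union of closed half-branches of real analytic curves.
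\end{theorem}

We do not know whether this holds for every closed subanalytic hypersurface which is locally a union of complex hypersurfaces.

In Sections 2 and 3 we deduce Theorems \ref{thm1} and \ref{thm3} from Theorem \ref{thm2}, which is proved in Section 4. That proof uses Segre varieties, as do \cite{D-F}, \cite{B-G} and \cite{S-S}, together with a connectedness argument taken from \cite[\S3]{Br1}.

We use Hironaka's theorems in the following form \cite{BM2} \cite{Wlo}. A reduced complex space has a smooth proper modification which is an isomorphism over its smooth part. A reduced hypersurface in a manifold acquires a normal crossing total transform under a smooth proper modification which is an isomorphism outside its singular set. For subanalytic sets we refer to \cite{BM1}.

\section{Gluing local first integrals}

In this Section $M$ is either a Levi-flat real analytic hypersurface or a parametrised set. In both cases every point has a neighbourhood $U$ such that
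\begin{equation}\label{eq2}
M_{reg}\cap U\subset\bigcup_{t\in[0,1]}\{P(\cdot,t)=0\},
\end{equation}
with $P$ as in \eqref{eq1}. In the real analytic case, apply Theorem \ref{thm2}(b) to the $(2n-1)$-dimensional components of the germ, substitute $(t_0,t_1)=(\cos\pi t,\sin\pi t)$, and take the product. We shall build $Y$ from the hypersurfaces $\{P=0\}$. They are not canonical, so we must first pass to quotients which are.

\begin{lemma}\label{lem1}
Let $f,f'$ be nonconstant holomorphic functions on an irreducible germ of complex space, vanishing at the base point, with $df\wedge df'=0$. Then $f$ and $f'$ have the same zero set.
\end{lemma}

\begin{proof}
We may normalise. At a generic point of a component of $\{f=0\}$ the space is then smooth, and $f=u^k$ for a coordinate $u$. There $f'$ is a function of $u$. So $f'$ is constant on the component, and this constant is its value $0$ at the base point. The converse inclusion is symmetric.
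\end{proof}

A {\bf chart} is a normal complex space $A$ of pure dimension $n$, with holomorphic maps $\pi:A\to X$ and $f:A\to\C$, subject to two conditions. The map $(\pi,f)$ has discrete fibres; and the set $A^\circ$ of points where $\pi$ is a local biholomorphism and $df\ne0$ is dense. The complement of $A^\circ$ is analytic. For $a\in A^\circ$, let $e(a)$ be the germ at $\pi(a)$ of the foliation defined by $f\circ\pi^{-1}$. The chart is {\bf simple} if $e$ is injective.

Given two charts $A$ and $B$, let $R_{AB}\subset A\times B$ be the closure of
$$R^\circ_{AB}=\{(a,b)\in A^\circ\times B^\circ\ |\ e(a)=e(b)\}.$$

\begin{lemma}\label{lem2}
The set $R_{AB}$ is analytic, of pure dimension $n$ if nonempty, and its two projections are open with discrete fibres. If $A$ and $B$ are simple, it is the graph of an isomorphism between open subsets of $A$ and $B$.
\end{lemma}

\begin{proof}
By the identity principle for $df_A\wedge df_B$, the set $R^\circ_{AB}$ is a union of connected components of the $n$-manifold $A^\circ\times_XB^\circ$. So $R_{AB}$ is a union of irreducible components of $A\times_XB$, and $R_{AB}\setminus R_{AB}^\circ$ is analytic and nowhere dense in it.

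Apply Lemma \ref{lem1} on each branch of $R_{AB}$ at a point $(a,b)$. We find that $f_B=f_B(b)$ wherever $f_A=f_A(a)$. Near $(a,b)$, the fibre of $R_{AB}$ over $a$ thus lies in a fibre of $(\pi_B,f_B)$, which is discrete. As $A$ is normal of dimension $n$, the projection to $A$ is open.

If two points of $R_{AB}$ had the same image in $A$, then by openness so would two points of $R^\circ_{AB}$. This is impossible when $B$ is simple. The projection is then injective, and by normality it is an open embedding. The same holds for the other projection.
\end{proof}

\begin{lemma}\label{lem3}
Every point $a$ of a chart $A$ has a neighbourhood with a holomorphic map to a simple chart, which commutes with $\pi$ and preserves $e$ on a dense open set.
\end{lemma}

\begin{proof}
Assume $f(a)=0$. By Lemma \ref{lem2} there are connected neighbourhoods $A_1\subset A_2$ of $a$ such that $R_{AA}\cap(A_1\times A_2)$ is a finite branched cover of $A_1$, with $(a,a)$ as the only point over $a$. Let $\hat f$ be the norm of $f\circ pr_2$ for this cover. It is holomorphic on $A_1$ by normality, and for generic $a_1\in A_1$
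$$\hat f(a_1)=\prod\{f(a_2)\ |\ a_2\in A_2\cap A^\circ,\ e(a_2)=e(a_1)\}.$$
This value depends only on $e(a_1)$. Moreover $\hat f\not\equiv0$, $\hat f(a)=0$ and $d\hat f\wedge df=0$.

By Lemma \ref{lem1}, $a$ is isolated in its fibre under $(\pi,\hat f)$. So $(\pi,\hat f)$ maps a neighbourhood of $a$ finitely onto a hypersurface $H$ of an open subset of $X\times\C$. This map lifts to the normalisation $B$ of $H$, which is a chart. Two generic points of $B$ with the same $e$ come from points of $A_1$ with the same $e$. They therefore have the same image in $H$, and are equal. Since a coincidence $e(b)=e(b')$ persists on neighbourhoods of $b$ and $b'$, the chart $B$ is simple.
\end{proof}

We now choose countably many charts, of two kinds. The first are open subsets of $X$ with Cartan coordinates, covering $M_{reg}$. For the second, cover $X$ by open sets $U$ as in \eqref{eq2}. Discard from $\{P=0\}\subset U\times\Omega$ the components of the form $U\times\{t_0\}$ or $H\times\Omega$, normalise what remains, and put $f=t$.

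Cover these charts by countably many neighbourhoods as in Lemma \ref{lem3}, leaving unchanged those of the first kind, which are already simple. Glue the resulting simple charts along the $R_{AB}$. The cocycle condition holds on dense sets, hence everywhere. Since the graphs $R_{AB}$ are closed, the result is Hausdorff. We obtain a normal space $Y_1$ with a map $\pi:Y_1\to X$, and a foliation having nonconstant holomorphic first integrals near every point.

The map $e$ is injective on the union $Y_1^\circ$ of the sets $A^\circ$. Hence each of the initial charts maps holomorphically to $Y_1$, because the local maps of Lemma \ref{lem3} agree on dense sets. The charts of the first kind give a section $\iota:M_{reg}\to Y_1^\circ$ of $\pi$. We set $N_0=\iota(M_{reg})$.

\begin{lemma}\label{lem4}
The map $\pi:\overline{N_0}\to\overline{M_{reg}}$ is proper.
\end{lemma}

\begin{proof}
Let $A$ be the chart of the second kind over $U$. The images in $U$ of $A\setminus A^\circ$ and of the components $H\times\Omega$ lie in countably many complex submanifolds of dimension less than $n$. They meet $M_{reg}$ in a meagre set. By \eqref{eq2}, the rest of $M_{reg}\cap U$ is covered by countably many sets $\pi(K_i)$, where $K_i\subset A^\circ\cap f^{-1}([0,1])$ is compact and $\pi$ is injective near $K_i$.

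By Baire's theorem, the union of the interiors in $M_{reg}$ of the sets $\pi(K_i)\cap M_{reg}$ is dense in $M_{reg}\cap U$. On such an interior $f\circ\pi^{-1}$ is a Cartan coordinate, so $\iota$ factors there through $K_i$. Hence, for every compact $K\subset U$, the part of $\overline{N_0}$ over the interior of $K$ lies in the image of $\pi^{-1}(K)\cap f^{-1}([0,1])\subset A$. This set is compact.
\end{proof}

The next step is a consequence of embedded resolution. For local monomialisation of more general first integrals, see \cite{Bel}.

\begin{lemma}\label{lem5}
Let $Z$ be a normal space with a codimension one foliation having a nonconstant holomorphic first integral near each point. There is a proper modification $Y\to Z$, with $Y$ smooth, on which every nonconstant germ of holomorphic first integral, normalised to vanish at the base point, is a monomial in suitable coordinates. It is an isomorphism over the points where both $Z$ and the foliation are regular.
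\end{lemma}

\begin{proof}
After a first resolution, $Z$ is smooth. Let $\Sigma$ be the singular set of the foliation. For $p\in\Sigma$ and a local first integral $f$, the germ $S_p=\{f=f(p)\}$ is independent of $f$, by Lemma \ref{lem1}. Near $p$, the set $\Sigma$ consists of critical points of $f$, so $f=f(p)$ on it. Thus $S_p$ induces $S_q$ at the nearby points $q\in\Sigma$.

These germs therefore glue to a hypersurface $S$ in a neighbourhood of $\Sigma$, which is locally a level set of a first integral. It is smooth outside $\Sigma$. An embedded resolution of $S$ is then trivial outside $\Sigma$, and extends by the identity to a modification of $Z$.

At a point over $\Sigma$, the zero set of a first integral has normal crossings, by Lemma \ref{lem1}. So the first integral is a monomial times a unit, and the unit can be absorbed in a coordinate. At the other points the foliation is regular, and a first integral is a power of a coordinate.
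\end{proof}

Let us finish the proof of Theorems \ref{thm1}(a) and \ref{thm3}. Apply Lemma \ref{lem5} to $Y_1$, and call $\F$ the foliation on $Y$. The sets $Y_1^\circ$ and $N_0$ lift isomorphically to $Y$, and (i) and (ii) hold. Put $N=\overline{N_0}$. Since $N\subset\pi^{-1}(M)$ and $\pi$ is a local biholomorphism along $N_0$, the set $N_0$ is open in $N$.

Fix $p\in N$. On a small polydisc $\Delta$ centred at $p$, the foliation has a primitive monomial first integral $g=y^\alpha$. By primitivity, the fibres $\Delta_c=\Delta\cap g^{-1}(c)$, $c\ne0$, are connected. Set
$$T=\{c\ne0\ |\ \emptyset\ne\Delta_c\subset\pi^{-1}(M)\}.$$
This is a subanalytic subset of $\C$ without interior points. Near $0$ it is a finite union of open half-branches of real analytic curves. Let $\gamma$ be the germ of $T\cup\{0\}$. We claim that $N=g^{-1}(\gamma)$ near $p$.

If $\Delta_c$ meets $N_0$, an open piece of it is mapped to a Levi plaque. In the real analytic case, an equation $\rho$ of $M$ vanishes on this plaque. In the parametrised case, the plaque lies in one of the hypersurfaces of \eqref{eq1}. In both cases $\Delta_c\subset\pi^{-1}(M)$ by the identity principle. Hence $N\subset g^{-1}(\gamma)$.

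Conversely, near $p$ the set $g^{-1}(T)$ is a smooth real hypersurface invariant by $\F$. A generic point $q$ of it lies in $Y_1^\circ$ and over $M_{reg}$, because $\dim(M\setminus M_{reg})\le2n-2$. Then $e(q)$ is the extension of the Levi foliation, so $q\in N_0$ by injectivity of $e$. As $g$ is open, we get $g^{-1}(\gamma)\subset N$. This proves the claim, and Theorem \ref{thm3}.

When $M$ is real analytic, we must still see that $\gamma$ consists of full branches. Let $c(t)=t^ku(t)$, $u(0)\ne0$, be the normalisation of a branch, with $c(t)\in T$ for small $t>0$. Some exponent of $g$ is odd, say $\alpha_1$. Let $(y_2,\dots,y_n)$ vary in a small ball avoiding the coordinate hyperplanes, and for small real $\tau$ put
$$y_1=\tau^k\big(u(\tau^{\alpha_1})\,y_2^{-\alpha_2}\cdots y_n^{-\alpha_n}\big)^{1/\alpha_1}.$$
Then $g(y)=c(\tau^{\alpha_1})$. The function $\rho(\pi(y))$ is real analytic in $(\tau,y_2,\dots,y_n)$ and vanishes for $\tau>0$, hence also for $\tau<0$. So for small $t<0$ the function $\rho\circ\pi$ vanishes on an open piece of $\Delta_{c(t)}$, and $c(t)\in T$. Theorem \ref{thm1}(a) is proved.

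\section{Separation of the branches}

We now prove Theorem \ref{thm1}(b). Take the model just constructed, and restrict it over a relatively compact open subset of $X$, chosen to contain $\overline{M_{reg}}$ if this set is compact. We keep the local notation $N=g^{-1}(\gamma)$. Comparing power series, one sees that every germ of holomorphic first integral is a function of the primitive monomial $g$.

Call $p\in N$ {\bf good} if near $p$ we have $N=\{\im h=0\}$, for a holomorphic first integral $h$ with $h(p)=0$. This is an open condition, and it holds at smooth points of $N$. Let $D$ be the set of points of $N$ which are not good. It is closed and disjoint from $N_0$.

\begin{lemma}\label{lem6}
Near each $p\in D$ we have $D=g^{-1}(0)$.
\end{lemma}

\begin{proof}
Outside $g^{-1}(0)$, $N$ is smooth. Suppose that a point $q\in g^{-1}(0)$ close to $p$ is good. At $q$ we have $g=u^r$, with $u$ a primitive monomial in suitable coordinates. So the plane curve $\Gamma=\{u^r\in\gamma\}$ has an equation $\im H(u)=0$, with $H$ holomorphic, of order $\ell$ say. It has $2\ell$ half-branches. Since $\gamma$ has an even number of half-branches, $r$ divides $\ell$.

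Hence $\sum_{\zeta^r=1}H(\zeta u)$ has order exactly $\ell$. It is real on $\Gamma$, and it has the form $H_1(u^r)$. Counting half-branches gives $\Gamma=\{\im H_1(u^r)=0\}$. Thus $\gamma=\{\im H_1=0\}$ and $p$ is good, a contradiction.
\end{proof}

So $D$ is a complex hypersurface of $Y$. For $p\in D$, let $b$ be the number of half-branches of $\gamma$, and let $k$ be the multiplicity of any of its branches. At nearby points of $D$, the curve $\gamma$ is replaced by its preimage under one of finitely many maps $u\mapsto u^r$. By relative compactness and (ii), there is an integer $m$ divisible by all the products $bk$ which occur.

Co-orient $\gamma\setminus\{0\}$ counterclockwise. These local choices are compatible. So $D$ has a neighbourhood $O$ such that $N^*=(N\cap O)\setminus D$ is a smooth co-oriented hypersurface, closed in $O\setminus D$. Cut $O\setminus D$ along $N^*$, and glue $m$ copies cyclically. We get an unramified cover of degree $m$, to which we lift $N^*$ as the wall between the first two copies. By the theorem of Grauert and Remmert \cite{G-R}, a finite unramified cover of the complement of a hypersurface extends to a finite normal cover. Call it $\tilde O\to O$, and let $\tilde D$ be the preimage of $D$.

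Near $p\in D$, this cover is the normalised pull-back by $g$ of the cover of a disc obtained in the same way from $\gamma$. A turn around the origin crosses $b$ walls. The latter cover therefore consists of $b$ discs, each with a coordinate $s$ such that $g=s^{m/b}$. A turn in one of these discs visits each of the $m$ copies once, so the disc contains exactly one lifted half-branch. If this is the lift of $c(t)=t^ku(t)$, $t>0$, then for a suitable choice of the root it is given by
$$s=\tau\,u(\tau^{m/bk})^{b/m},\qquad\tau>0.$$
This formula defines $\tau$ as a holomorphic coordinate on the $s$-disc. Thus, near each point of $\tilde D$, the lift of $N^*$ is $\{\tau>0\}$, where $\tau$ is a holomorphic first integral.

The germ $\{\im\tau=0\}$ is independent of the choices. Indeed, changing $g$ changes $s$ by a coordinate change. Moving to a nearby point of $D$, where $g=u^r$, replaces $b$ by $rb$ and multiplies $s$ by a constant. So any two choices of $\tau$ differ by a germ of biholomorphism of $(\C,0)$. It preserves the positive half-axis, hence the real axis.

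The lifting of $N^*$ extends to a section of the cover over a neighbourhood $O_1\subset O\setminus D$ of $N^*$. Choose a neighbourhood $O'$ of $D$ with $\overline{O'}\subset O$. Glue $\tilde O|_{O'}$ to $O_1\cup(Y\setminus\overline{O'})$ by means of this section over $O_1\cap O'$. The graph of the gluing map is closed, so we obtain a normal Hausdorff space $\tilde Y\to Y$. The union $S$ of $\tilde D$ and of the lift of $N\setminus D$ is proper over $N$, and closed in $\tilde Y$.

Along $S$ we have compatible germs of hypersurfaces: $\{\im\tau=0\}$ at points of $\tilde D$, and the lift of $N$ elsewhere. After shrinking $\tilde Y$ around $S$, they glue to a closed subset $\tilde N$. It is locally of the form $\{\im h=0\}$, with $h$ a nonconstant holomorphic first integral.

Finally, apply Lemma \ref{lem5} to $\tilde Y$. The preimage of $\tilde N$ is locally $\{\im y^\alpha=0\}$. Nothing has changed near $N_0$, and the closure of $N_0$ is still proper over $\overline{M_{reg}}$. This proves Theorem \ref{thm1}(b).

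Note that $N_0$ need not be dense in this second model, since we have added the sides $\{\tau<0\}$. Compactness was used only to find $m$; we do not know whether (b) holds without it.

\begin{example}\label{ex2}{\rm
The hypersurface $M=\{\im z_1z_2=0\}\subset\C^2$ has no model with $N$ smooth. Otherwise, by (ii), the lifts of the points $(r,r^{\sqrt2})$, $r\to0^+$, accumulate at a point where $N=\{\im y_1=0\}$. The function $z_1z_2$ is real on $N_0$, so near that point it is a nonconstant function of $y_1$. Then $z_1$ and $z_2$ are units times positive powers of $y_1$. This is incompatible with $|z_2|=|z_1|^{\sqrt2}$.}
\end{example}

\section{Segre varieties and webs}

Let $M$ be as in Theorem \ref{thm2}, and let $\rho(z,\bar z)$ be a real generator of its ideal. The complexified germ $\rho(z,w)$ is irreducible \cite{Car} \cite[\S2]{B-G}. It has no factor depending on $z$ alone or on $w$ alone, since $M$ lies in no complex hypersurface. In any small neighbourhood of the origin, we denote by $V$ the irreducible component of $\{\rho=0\}$ through the origin. The zero sets of the functions $\rho(\cdot,w)$ are the {\bf Segre varieties}. The origin is dicritical exactly when $\rho(z,0)\equiv0$ \cite{PSS}; we only use this as a distinction of cases.

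Call $x\in M_{reg}$ {\bf ordinary} if $d\rho\ne0$ at $x$. Ordinary points are dense in $M_{reg}$. If $F$ is a Cartan coordinate at such a point and $\bar F(w)=\overline{F(\bar w)}$, then near $(x,\bar x)$
\begin{equation}\label{eq3}
V=\{F(z)=\bar F(w)\}.
\end{equation}
The points $(x,\bar x)$ form a maximal totally real submanifold of $V$. So a proper analytic subset of $V$ meets it in a nowhere dense set.

The basic fact is that a meromorphic map on $V$ which is locally a function of $z$ is algebraic over the functions of $z$.

\begin{lemma}\label{lem7}
Let $h$ be a germ of meromorphic map from $V$ to $\C P^k$, such that $\Phi=(z,h)$ has generic rank $n$. There are arbitrarily small neighbourhoods $U_1\times U_2$ of the origin, with $U_1$ a polydisc, for which the image of $V$ by $\Phi$ is an irreducible closed analytic subset of $U_1\times\C P^k$, of dimension $n$, projecting onto $U_1$.
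\end{lemma}

\begin{proof}
We first find a closed analytic subset $S\subset V$ which is finite and surjective over $U_1$. If $\rho(z,0)\equiv0$, take $S=U_1\times\{0\}$. Otherwise $\rho(0,w)\not\equiv0$, by reality, and we choose $v\in\C^n$ with $\rho(0,\tau v)\not\equiv0$. Take for $U_2$ a small ball, and then $U_1$ small enough. By Weierstrass preparation, $\{\rho=0\}\cap(U_1\times(\C v\cap U_2))$ is finite over $U_1$. Let $S$ be one of its irreducible components through the origin.

Let $\sigma:\tilde V\to V$ be a resolution of the graph of $h$. The manifold $\tilde V$ is connected, and $\Phi$ is holomorphic on it, of rank at most $n$. The image in the statement is $\Phi(\tilde V)$. The set $\sigma^{-1}(S)$ is proper and surjective over $U_1$, hence so is one of its irreducible components, say $E$. By Remmert's proper mapping theorem, $Z=\Phi(E)$ is an irreducible closed analytic subset of $U_1\times\C P^k$. It has dimension $n$.

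At a generic point $q\in E$, the map $z:E\to U_1$ is a submersion. So $\Phi$ has constant rank $n$ near $q$ in $\tilde V$, and it maps a neighbourhood of $q$ onto an $n$-dimensional submanifold. The restriction $\Phi|_E$ is a submersion to that submanifold at $q$. Hence a smaller neighbourhood of $q$ in $\tilde V$ is mapped into $Z$. The analytic set $\Phi^{-1}(Z)$ thus has interior points, and equals $\tilde V$.
\end{proof}

The last paragraph is Brunella's argument. The gain comes from applying it to a component of the full preimage of $S$, which is proper over the base.

Apply the Lemma to $h=[d_z\rho]\in\C P^{n-1}$. By \eqref{eq3} we have $h=[dF(z)]$ near ordinary points, so the rank hypothesis holds. We obtain an irreducible $W\subset PT^*U_1$. Among all possible neighbourhoods, choose one for which the degree of $W$ over $U_1$ is minimal. Then $W$ stays irreducible over every smaller polydisc centred at $0$, since otherwise the Lemma would produce a set of smaller degree. For a small polydisc $U$ we have
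\begin{equation}\label{eq4}
(z,[d_z\rho(z,w)])\in W\quad\hbox{whenever } z,w\in U,\ \ \rho(z,w)=0,\ \ d_z\rho(z,w)\ne0.
\end{equation}
In particular $W$ contains the graph of $[dF]$ near ordinary points. So the contact distribution is integrable on $W$, which is therefore a web. Being closed, it contains all the complex tangent hyperplanes of $M_{reg}\cap U$.

Let us now look for a first integral. Call a complex hypersurface of an open subset of $U$ {\bf invariant} if its tangent hyperplanes at regular points belong to $W$.

\begin{lemma}\label{lem8}
Let $G\not\equiv0$ be a locally uniform limit on $U$ of functions $\lambda_k\rho(\cdot,w_k)$, with $\lambda_k\in\C$ and $w_k\in U$. Then $\{G=0\}$ is invariant.
\end{lemma}

\begin{proof}
The set $\{\rho=0,\ d_z\rho=0\}$ has dimension at most $2n-2$. So for a dense set of $w$ its slice has dimension at most $n-2$, and the Segre variety of $w$ is invariant by \eqref{eq4}. Perturbing the $w_k$, we get $G=\lim G_k$ with $\{G_k=0\}$ invariant.

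Near a regular point of $\{G=0\}$, take coordinates $(z',z_n)$ in which this set is $\{z_n=0\}$. For large $k$, the set $\{G_k=0\}$ is there a branched cover of a fixed ball, whose sheets $z_n=\phi_{k,j}(z')$ tend uniformly to $0$. The subharmonic functions $\sum_j|\phi_{k,j}|^2$ tend uniformly to $0$, so their Laplacians tend to $0$ as measures. Outside the branch locus these Laplacians equal $4\sum_j|\partial\phi_{k,j}|^2$. Hence each $(z',0)$ is a limit of regular points of the $\{G_k=0\}$ at which the tangent hyperplane tends to $\{dz_n=0\}$. We conclude because $W$ is closed.
\end{proof}

\begin{lemma}\label{lem9}
There are a polydisc $U'\subset U$ centred at $0$ and a polynomial $Q\in\mathcal O(U')[t]$, not of the form $a(z)b(t)$, such that $\{Q(\cdot,t)=0\}$ is invariant whenever $Q(\cdot,t)\not\equiv0$.
\end{lemma}

\begin{proof}
Suppose first that $\rho(z,0)\not\equiv0$. As in \cite{S-S}, we use the Segre varieties of the points of a line. Choose $v$ with $\rho(0,tv)\not\equiv0$, and let $Q$ be the Weierstrass polynomial in $t$ of $\rho(z,tv)$. Lemma \ref{lem8} gives invariance. If $Q$ were a product $a(z)b(t)$, it would be a positive power of $t$, and $\rho(z,0)$ would vanish identically.

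Suppose now that $\rho(z,0)\equiv0$. The analytic set $B=\{w\ |\ \rho(\cdot,w)\equiv0\}$ has codimension at least two at the origin, because $\rho$ has no factor depending on $w$ alone. Choose $v$ such that
$$\rho(z,\tau v)=a(z)\tau^{j_0}+O(\tau^{j_0+1}),\qquad a\not\equiv0,$$
and choose $z_0\in U$ with $a(z_0)\ne0$. The hypersurface $\{\rho(z_0,\cdot)=0\}$ passes through the origin. It therefore contains a holomorphic arc $\eta(s)$, with $\eta(0)=0$, which is not contained in $B$. Expand
$$\rho(z,\eta(s)+\tau v)=\sum a_{ij}(z)s^i\tau^j,$$
and consider the Newton polygon of the set of $(i,j)$ with $a_{ij}\not\equiv0$.

We have $a_{00}\equiv0$. One end of the polygon is $(0,j_0)$, whose coefficient $a$ does not vanish at $z_0$. The other end is a point $(i_0,0)$, because $\eta$ is not contained in $B$. Its coefficient vanishes at $z_0$, because $\rho(z_0,\eta(s))\equiv0$. Hence the coefficients at the two ends of some compact edge are linearly independent. Let $\mu i+\nu j=\ell$ be the equation of that edge, with $\mu,\nu$ positive integers. Then
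$$Q(z,t)=\sum_{\mu i+\nu j=\ell}a_{ij}(z)t^j=\lim_{s\to0}s^{-\ell}\rho\big(z,\eta(s^\mu)+ts^\nu v\big)$$
is not a product, and Lemma \ref{lem8} applies to each $Q(\cdot,t)$.
\end{proof}

Replace $U$ by $U'$. The roots of $Q$ are not all constant. So the closure of $\{Q=0\}$ in $U\times\C P^1$ has an irreducible component $Z$ which projects onto $U$ and on which $t$ is not constant. Near a generic point, $Z$ is the graph of a function $c(z)$ whose levels are invariant. Thus $(z,c(z))\mapsto(z,[dc(z)])$ is a meromorphic map from $Z$ to $W$. It is generically finite and, $W$ being irreducible, dominant.

Take the elementary symmetric functions of the values of $t$ on the fibres of this map. They are meromorphic on $W$. They are constant along the leaves, since all the branches $c$ over a given sheet of $W$ define the foliation of that sheet. As $t$ is not constant, one of them, say $f$, is not constant. This proves Theorem \ref{thm2}(a).

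For (b) we need a first integral which is real on $M$. Pull $f$ back to $V$, and set $f^*(z,w)=\overline{f(\bar w,\bar z)}$. Near a generic ordinary point we have $f=\phi(F(z))$ for some function $\phi$ of one variable. By \eqref{eq3},
$$f^*=\bar\phi(\bar F(w))=\bar\phi(F(z)).$$
One of the meromorphic functions $f+f^*$ and $i(f-f^*)$ is not constant; call it $h$. Near generic ordinary points it is a function of $F(z)$, and it is real on $M$.

By Lemma \ref{lem7}, the image of $(z,h)$ is an irreducible hypersurface of $U_1\times\C P^1$, for some polydisc $U_1$. Every line bundle on $U_1\times\C P^1$ comes from $\C P^1$, so this hypersurface is the divisor of a form $P$ as in (b). It contains no $U_1\times\{t\}$, because $h$ is not constant. Shrink $U$ once more. For a dense set of $x\in M_{reg}\cap U$, the Levi plaque through $x$ lies in $\{P(\cdot,t)=0\}$, with $t=h(x,\bar x)\in\R$. By compactness of $\R P^1$ every plaque lies in such a set, and by the identity principle so does every leaf. Theorem \ref{thm2} is proved.

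\begin{proof}[Proof of Corollary \ref{cor1}]
If $M$ is Levi-flat, take $a=(a_0,\dots,a_d)$ from Theorem \ref{thm2}(b). The resultant of $P(z,\cdot)$ and its conjugate vanishes on $M_{reg}$, so it is divisible by $\rho$. Since $P$ has no root independent of $z$, the complexification of this resultant is not identically zero. Thus $M$ is a component of $a^{-1}(R_d)$, which is not the whole germ of $\C^n$.

Conversely, let $M$ be such a component. Near a generic point of $M_{reg}$ the roots of the form $a(z)$ are holomorphic functions $c_i(z)$, and $c_i=\bar c_j$ on $M$ for some $i,j$. Then $c_i+c_j$ and $c_ic_j$ are real on $M$. They are not both constant, since the image of $a$ is not contained in $R_d$. So $M$ is Levi-flat.
\end{proof}

We end with the two subanalytic examples announced in the Introduction.

\begin{example}\label{ex3}{\rm
Let $\lambda=\sqrt2$ and
$$M=\{(r_1e^{i\theta},r_2e^{i\lambda\theta})\ |\ r_1,r_2\ge0,\ |\theta|\le1\}\subset\C^2.$$
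This is a closed subanalytic set. Its regular part is Levi-flat, with foliation given by $\omega=dz_2/z_2-\lambda\,dz_1/z_1$. We claim that $M$ has no model.

Suppose it has one. Applying Theorem \ref{thm1}(a) to the real analytic hypersurface $N$, we may assume that $\F$ has a monomial first integral at each point of $\overline{N_0}$. The lifts of the points $(r,r^\lambda)$, $r\to0^+$, accumulate at some $p\in\overline{N_0}$. Near $p$, the foliation is defined by $\omega$ and also by a monomial $g=y^\alpha$.

Along each component of $\{z_1z_2=0\}$ through $p$, the residue of $\omega$ is not zero, since $\lambda$ is irrational. The component is therefore invariant by $\F$, and $g$ vanishes on it. So $z_1$ and $z_2$ are units times monomials, and $\omega=\sum\mu_i\,dy_i/y_i+dH$ with $\mu\in\R^2\setminus\{0\}$ and $H$ holomorphic. The equation $\omega\wedge dg=0$ gives $\mu=\kappa\alpha$, with $\kappa\ne0$. Hence
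$$\log|z_2|-\lambda\log|z_1|=\kappa\log|g|+O(1).$$
The right side tends to infinity at $p$, while the left side vanishes on our sequence.}
\end{example}

\begin{example}\label{ex4}{\rm
For a real analytic $\varphi:{\mathbb S}^1\to\C$, consider the parametrised set
$$M_\varphi=\bigcup_{\lambda\in{\mathbb S}^1}\{z_2=\lambda z_1+\varphi(\lambda)z_1^2\}.$$
Brunella \cite[\S2]{Br1} suggested that its analyticity at the origin should be governed by the algebraicity of $\varphi$.

Suppose that some open piece of the regular part of $M_\varphi$, close to $0$, is tangent to a web on a polydisc centred at $0$. The slope $p=\lambda+2\varphi z_1$ then satisfies a nontrivial polynomial equation with coefficients holomorphic in $z$. So does $\varphi=(z_1p-z_2)/z_1^2$, say $Q(z,\varphi)=0$. By analytic continuation,
$$Q(z_1,\lambda z_1+\varphi(\lambda)z_1^2,\varphi(\lambda))=0$$
for all small $z_1$ and all $\lambda\in{\mathbb S}^1$. If $Q_0$ is the homogeneous part of $Q$ of lowest degree in $z$, we get $Q_0(1,\lambda,\varphi(\lambda))=0$. So $\varphi$ is an algebraic function. Conversely, if $\varphi$ is algebraic then $M_\varphi$ is semialgebraic.

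By Theorem \ref{thm2}, the germ of $M_\varphi$ at $0$ is therefore contained in a real analytic hypersurface if and only if $\varphi$ is an algebraic function, not necessarily a Laurent polynomial. For $\varphi(\lambda)=e^\lambda$ there is no web, although Theorem \ref{thm3} applies.}
\end{example}

\end{document}
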